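\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\bs}{\backslash}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\q}{\mf{q}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Eisenstein Series on Loop Groups and Adjoint $L$-functions}
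\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define the constant term and the Whittaker coefficient of a loop group Eisenstein series over a number field with respect to the opposite parabolic subgroups. This requires an invariant measure for the opposite unipotent radical at the archimedean places. We construct such a measure for every large real level and prove the archimedean Gindikin-Karpelevich formula for it. For the series induced from an unramified cusp form on a split simple group, the opposite constant term converges absolutely and is an infinite product of ratios of completed $L$-functions, among them the adjoint $L$-function. The reciprocals of the denominators appear in the opposite Whittaker coefficient.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Langlands \cite{Lan} found automorphic $L$-functions in the constant terms of Eisenstein series, and their reciprocals occur in the Whittaker coefficients. The supply of such $L$-functions is limited by the list of Dynkin diagrams. For example $E_8$ is not a proper Levi subgroup of any simple group, so none of its $L$-functions occurs. The hope of passing this barrier is a principal motive for Garland's theory of Eisenstein series on loop groups \cite{Gar1,Gar2,Gar3}. D. Liu \cite{Liu} extended the theory to number fields. In his Problems (A) and (B) he pointed to the absence of Haar measures, and asked whether the constant and non-constant coefficients contain new $L$-functions.

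For the standard parabolic subgroups they do not. The constant terms of a maximal parabolic cuspidal series give back only the inducing data, and its generic Fourier coefficients vanish \cite{Sha,Gar3}, \cite[\S4.3]{Liu}. But a loop group has a second family of parabolic subgroups, opposite to the standard ones and not conjugate to them. Braverman and Kazhdan \cite{BK} proposed to use these, and developed the idea over function fields. The non-archimedean local integrals were computed in \cite{BFK,BGKP,BKP}. Over a number field the opposite constant term has remained undefined, because the opposite unipotent radical had no measure at the archimedean places. Garland, Miller and Patnaik describe this obstacle in the introduction of \cite{GMP}. In this paper we construct the measure and compute both opposite coefficients.

We use the notation of \cite{Liu}. Let $G$ be a split simple simply connected group over a number field $F$, with root system $\Phi$ and dual Coxeter number $h^\vee$. For a place $v$ let $\wh G(F_v((t)))$ be the central extension of $G(F_v((t)))$ by $F_v^\times$. Let $K_v$ be the standard maximal compact subgroup of $G(F_v)$, let $\wh K_v$ be its loop analogue, and put
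\[
X_v=\wh G(F_v((t)))/\wh K_v,\qquad N^-(F_v)=\ker\big(G(F_v[t^{-1}])\to G(F_v)\big).
\]
Then $N^-$ is the unipotent radical of the opposite parabolic subgroup $P^-$. A function $\vp$ on $X_v$ has \emph{level} $s$ if $\vp(cx)=|c|^s\vp(x)$ for central $c$. We always write
\[
k=s-h^\vee.
\]
The spherical vector $\chi_\la(ua\wh K_v)=|a|^{\la+\wt\rho}$ has level $s$ when $\la\in kL+\mf h^*$, where $L$ is the basic fundamental weight. An example is the height function $h_s=\chi_{kL-\rho}$. A \emph{measure of level} $s$ is a functional $\vp\mapsto\int(\vp/h_s)\,dm$ on functions of level $s$, where $m$ is a $\sigma$-finite measure on $X_v/F_v^\times$. The loop group acts on these functionals by translation. Let $\zeta_v(x)$ be $\Gamma_\R(x)$, $\Gamma_\C(x)$ or $(1-q_v^{-x})^{-1}$, and put $\bc_v(x)=\zeta_v(x)/\zeta_v(x+1)$.

\begin{thm}\label{local}
Let $F_v=\R$ or $\C$, and let $s>25h^\vee$ be real. There is a measure $\mu_v$ of level $s$ on $X_v$ which is invariant under $K_v$, invariant and ergodic under $N^-(F_v)$, and satisfies
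\begin{equation}\label{GK}
\mu_v(\chi_{kL+\la})=\prod_{j\ge1}\prod_{\al\in\Phi}
\frac{\bc_v(\pr{kL+\la}{(\al+j\delta)^\vee})}{\bc_v(\pr{kL}{(\al+j\delta)^\vee})}.
\end{equation}
Here $\la\in\mf h^*$ is any element with $|\re\pr{\la}{\al^\vee}|<k$ for all long roots $\al$, and the integral converges absolutely.
\end{thm}

At a finite place, a multiple of the counting measure on the $N^-(F_v)$-orbit of the base point has the same properties, by \cite{BGKP}. Let $\mu_\A$ be the product of all the $\mu_v$.

Let $f$ be an unramified cuspidal eigenform on $G(\A)$, and let $\pi$ be the associated representation. Let $\sigma(\q)$ be the loop rotation by an idele with $|\q|>1$. The Eisenstein series $E(s,f,g)$ converges absolutely on $\wh G(\A\langle t\rangle)\sigma(\q)$ when $s>\max(25h^\vee,c_\q)$, where $c_\q$ is the constant of \cite[Theorem 1.2]{Liu}. For $m\in G(\A)$ we define the opposite constant term
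\[
E_{P^-}(s,f,m\sigma(\q))=\int_{N^-(F)\bs N^-(\A)}E(s,f,um\sigma(\q))\,du
\]
to be the integral of $E(s,f,\cdot)$, modulo $N^-(F)$, against the translate of $\mu_\A$ by $m\sigma(\q)$. See \S\ref{defct}.

Let $R_j$ be the adjoint representation of the dual group $G^\vee$ if $j$ is divisible by the ratio of the squared root lengths of $G$. Otherwise let $R_j$ be the irreducible representation whose highest weight is the highest short root of $G^\vee$. Thus $R_j=\Ad$ for all $j$ if $G$ is simply laced. We write $L^*$ and $\zeta_F^*$ for Euler products over all places, the archimedean ones included.

\begin{thm}\label{global}
Let $|\q|>1$ and $s>\max(25h^\vee,c_\q)$. The integral defining $E_{P^-}$ converges absolutely, and
\[
E_{P^-}(s,f,m\sigma(\q))=f(m)\prod_{j=1}^\infty
\frac{L^*(jk,\pi,R_j)}{L^*(jk+1,\pi,R_j)}
\left(\frac{\zeta_F^*(jk+1)}{\zeta_F^*(jk)}\right)^{\dim R_j}.
\]
\end{thm}

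The zeta factors do not depend on $f$. They come from the normalization of $\mu_\A$, and they make the product of Gamma factors converge. For $G=E_8$ the theorem produces the completed $L$-function of degree $248$.

The same measure defines a Whittaker coefficient $E^-_\psi$ along the opposite Borel subgroup (\S\ref{whit}). Let $S$ be a finite set of places containing the archimedean places and those dividing the different of $F$.

\begin{thm}\label{whittaker}
Let $a\in T(F_S)$ and $\q\in F_S^\times$ satisfy the integrality condition \eqref{supp}. Under the assumptions of Theorem \ref{global},
\[
E^-_\psi(s,f,a\sigma(\q))=J_S(a,\q)\prod_{j=1}^\infty\frac1{L^S(jk+1,\pi,R_j)}
\left(\frac{\zeta_F^S(jk+1)}{\zeta_F^S(jk)}\right)^{\dim R_j},
\]
where $J_S$ is the integral \eqref{JS} over the places of $S$. If $f$ is $\psi$-generic and $s$ is large, then this coefficient is non-zero for suitable $a$ and $\q$.
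\end{thm}

Most of the work lies in Theorem \ref{local}. We run a Brownian motion on the symmetric space of the loop group, with the loop rotation as time. Its stationary law is semi-invariant under the opposite Borel subgroup. A control argument shows that small translations by positive root subgroups move this law only a little in total variation. From this we deduce that its ergodic components have the symmetries of the Haar measure on a horosphere. The symmetries give two recursions for the left side of \eqref{GK}. They imply that the ratio of the two sides is entire, periodic and bounded, hence constant.

The closest earlier measures are the following. Pickrell \cite{Pi1} constructed a bi-invariant measure on a completion of the loop group of a compact group. He conjectured that its diagonal distribution is an affine $\bc$-function, and \eqref{GK} for $F_v=\C$ has the shape he predicted. The idea of removing rank one factors from both ends, used in \S\ref{rigid}, appears in his heuristic argument \cite{Pi2}. For complex groups Baverez \cite{Bav} recently constructed measures on holomorphic loops with a Kac-Moody covariance property, and our auxiliary measure $\nu$ is of the same nature. The description of $\nu$ by exponential functionals extends Dufresne's identity \cite{Duf}. The control argument follows the strategy of Lebeau and Robbiano \cite{LR}.

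Our results have two limits. The bound $25h^\vee$ comes from a moment estimate, and we do not expect it to be sharp. More seriously, $\mu_v$ depends on $s$ and is constructed only for real $s$. We therefore do not transfer the entirety of $E(s,f,g)$, proved over $\mathbb Q$ in \cite{GMP}, to the opposite coefficients, and we obtain no analytic continuation of the $L$-functions.

\section{Loop Groups and Their Symmetric Spaces}

In this section we fix the local notation and introduce the Laplacian and its diffusion. For the structure theory see \cite{Gar1,Kac,Liu}. In Sections 2--4, $F$ is a local field of characteristic zero and we drop the index $v$.

\subsection{Notation}

Let $\wt\Phi$ be the affine root system, with simple roots $\wt\Delta=\Delta\cup\{\al_0\}$, where $\Delta=\{\al_1,\dots,\al_n\}$. Long roots have square length $2$, and $\wt\rho=\rho+h^\vee L$. The affine Weyl group $\wt W=W\ltimes Q^\vee$ has simple reflections $w_i$ and translations $T_\xi$. We take its representatives in $\wh K$. The longest element of $W$ is $w_\Delta$. We write $T_c$ for the maximal compact subgroup of the torus $T(F)$ of $G(F)$.

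Let $\wt X=\wt G(F((t)))/\wt K$, where $\wt G=\wh G\rtimes\sigma(F^\times)$ and $\wt K$ is generated by $\wh K$ and the rotations of absolute value $1$. It contains $X$, and we denote its base point by $o$. Put $\ov X=\wt X/F^\times$. Functions and measures of level $s$ on $\wt X$ are defined as on $X$, and $(g\mu)(\vp)=\mu(\vp(g\,\cdot))$. If $\Psi>0$ has level $s$, then $\Psi\mu$ is an ordinary measure on $\ov X$.

For a real root $\be>0$ let $G_\be$ be the corresponding image of $SL_2(F)$. It contains the elements $x_{\pm\be}(z)$, $h_\be(y)$ and the maximal compact subgroup $K_\be$. Let $dz$ be $dx$ on $\R$, $2dxdy$ on $\C$, and of mass $1$ on the ring of integers $\mathcal O$ otherwise. If a function $J$ on $G_\be/K_\be$ satisfies $J(x_\be(z)h_\be(y))=|y|^{x+1}J(1)$, then
\begin{equation}\label{rk1}
\int_FJ(x_{-\be}(z))\,dz=\bc(x)J(1)\qquad(x>0).
\end{equation}

Let $U^-$ be generated by the negative real root subgroups. For $\theta\subsetneq\wt\Delta$ let $G_\theta$ be generated by the $G_\al$, $\al\in\theta$, and let $U_\theta^\pm$ and $K_\theta$ be its usual subgroups. Then $U^-=U_\theta^-\ltimes N_\theta^-$, and $G_\theta$ normalizes $N_\theta^-$. We have $N^-=N_\Delta^-$, and we write $N_i^-$ for $N^-_{\{\al_i\}}$.

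For $w\in\wt W$ put $\wt\Phi_w=\wt\Phi_+\cap w\wt\Phi_-$ and $N_w=\prod_{\be\in\wt\Phi_w}U_\be$, with the product of the measures $dz$. The sum of the roots in $\wt\Phi_w$ is $\wt\rho-w\wt\rho$. The group $N_w$ acts properly on $\ov X$, so there is a Borel function $\vt_w\ge0$ on $\ov X$ with $\int_{N_w}\vt_w(ux)\,du=1$. If $\mu$ and $\vp\geq 0$ are $N_w$-invariant, then $\mu(\vp\vt_w)$ does not depend on the choice of $\vt_w$. It is the integral of $\vp$ modulo $N_w$.

\subsection{The Laplacian}\label{lap}

From here to the end of Section 3, $F=\R$ or $\C$ and $e=[F:\R]$. Put
\[
\mf a=\mf h_\R,\qquad \ov{\mf a}=\mf a\oplus\R d,\qquad \wt{\mf a}=\ov{\mf a}\oplus\R c,
\]
with groups $A$, $\ov A$, $\wt A$. For $\la\in\wt{\mf a}^*$ let $H_\la\in\wt{\mf a}$ be the dual vector, or its projection to $\ov{\mf a}$. We write $a^\la=\exp\pr{\la}{\log a}$, so that $|a|^\la=a^{e\la}$. The Iwasawa decomposition identifies $\wt X$ with the group $\wt A\wh U$, and $\ov X$ with $\ov A\wh U$. We write $x=a(x)v$ for $x\in\ov X$, and $r(x)=\pr{\delta}{\log a(x)}$. The function $r$ is $\wh G$-invariant and $X=\{r=0\}$.

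Let $\mf n$ be the positive nilpotent subalgebra of $\wt{\mf g}_F$, viewed over $\R$. We grade it by
\[
\deg\be=6(\wt\rho,\be)\in\mathbb Z_{\ge2}.
\]
Let $Z\mapsto Z^*$ be the antilinear anti-involution which exchanges the Chevalley generators. The form $\re(Y,Y^*)$ is positive definite on $\mf n$. The letter $E$ will run over an orthonormal basis of $\mf n$ consisting of real and imaginary root vectors. The graded pieces of $\mf n$ have bounded dimension, and $\|[Y,Y']\|\le C\|Y\|\|Y'\|$ for homogeneous $Y$ and $Y'$.

Let $\wh U_M$, $\wt X_M$, $\ov X_M$ be the finite dimensional quotients obtained by discarding the degrees greater than $M$. A \emph{cylinder function} is a smooth function on some $\wt X_M$. A \emph{test function} is a function in $h_sC_c^\infty(\ov X_M)$.

The group $G_{\al_i}$ acts smoothly on the quotients of $\wt X$ by the $G_{\al_i}$-stable normal subgroups of finite codimension in $\wh U$. These quotients are cofinal with the $\wt X_M$. So if $g$ runs over a finite product of groups $G_\be$, the image of $gx$ in $\wt X_M$ is a smooth function of $g$ and finitely many coordinates of $x$. Applying this also to $x=g^{-1}(gx)$, we get the following property.
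\begin{itemize}
\item[(C)] Let $g$ run over a compact subset of such a product, and let $\vp$ be a test function with $M$ large in terms of the product. Then $\vp(gx)/h_s(x)$ is continuous and bounded in $(g,x)$, and it vanishes unless $a(x)$ lies in a fixed compact set.
\end{itemize}

The Laplacian of $\wt X$ is the left invariant operator on $\wt A\wh U$ given by
\[
\mathcal D=D_{\wt{\mf a}}-2eH_{\wt\rho}+2\sum_EE^2,
\]
where $D_{\wt{\mf a}}$ is the Laplacian of the standard form. On a cylinder function the sum is finite.

Let $\mf k=\{Z\mid Z^*=-Z\}$, and let $p$ be the projection of the completed Lie algebra along $\mf k$ onto the Lie algebra of $\wt A\wh U$. For $Z\in\wt{\mf g}_F$ define $(Z\cdot\vp)(x)$ to be the derivative of $\vp$ at $x$ along the left invariant vector field $-p(\Ad(x^{-1})Z)$.

\begin{lemma}\label{casimir}
This is a representation of the real Lie algebra $\wt{\mf g}_F$ on cylinder functions. It is the derivative of the group action along conjugates of real root subgroups. In this representation
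\[
\mathcal D=\Omega_0+2\sum_EE^*E,\qquad \Omega_0=D_{\wt{\mf a}}+2eH_{\wt\rho}-D_{i\mf a},
\]
where the Laplacian $D_{i\mf a}$ of $T_c$ is present only for $F=\C$.
\end{lemma}
\begin{proof}
Consider the functions $x\mapsto(x^{-1}y,x^{-1}y')$, where $y,y'$ lie in an integrable highest weight module with its hermitian product. As $\mf k$ acts by skew operators, $Z\cdot$ acts on these functions through its action on $y$ and $y'$. Their differentials separate tangent vectors. This gives the first two assertions.

The representation is restricted, and for $F=\C$ the element $ic$ acts by zero. So $\Omega=\Omega_0+2\sum E^*E$ is the Casimir operator of the form $\re(\,,)$, and it commutes with $\wt{\mf g}_F$ by \cite[Theorem 2.6]{Kac}. Hence $\Omega-\mathcal D$ commutes with the action of $\wt{\mf a}\oplus\mf n$. We have $(Z\cdot\vp)(o)=0$ for $Z\in\mf k$, and $E-E^*\in\mf k$. Therefore $(\Omega-\mathcal D)\vp$ vanishes at $o$ for every $\vp$, and then so do all its derivatives. Thus $\Omega-\mathcal D$ kills the real analytic cylinder functions, so it is zero.
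\end{proof}

\subsection{The diffusion}

We fix $k>24h^\vee$ and put
\[
\la_*=(k/h^\vee)\wt\rho,\qquad\chi_*=\chi_{\la_*}.
\]
For real $\la$ with $\pr\la c=k$ and a cylinder function $f$ on $\ov X$ one has
\begin{equation}\label{doob}
\mathcal D(\chi_\la f)=\chi_\la(2\mathcal L_\la f+\epsilon_\la f),\qquad
\mathcal L_\la=\tfrac12D_{\mf a}+eH_\la+\sum_EE^2,
\end{equation}
where $\epsilon_\la=e^2((\la,\la)-(\wt\rho,\wt\rho))$. The operator $\mathcal L_\la$ generates a left invariant diffusion $x_\tau$ on each Lie group $\ov X_M$, and hence on $\ov X$. Explicitly $x_\tau=u_\tau\exp H_\tau$, where $H_\tau$ is a Brownian motion along $\mf a$ with drift $eH_\la$, and
\begin{equation}\label{sde}
du_\tau=u_\tau\circ\sum_E\sigma_E(\tau)E\,dW^E_\tau,\qquad
\sigma_E(\tau)=\sqrt2\exp\pr{\be}{H_\tau}.
\end{equation}
Here $\be$ is the root of $E$, the $W^E$ are independent Brownian motions, and $\circ$ is the Stratonovich differential. For $x\in\wt X$ define a measure of level $s$ by
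\[
P_\tau(x)(\vp)=\exp(\epsilon_\la\tau/2)\,\chi_\la(x)\,\Ex_x[(\vp/\chi_\la)(x_\tau)].
\]
By the Cameron-Martin formula for $H_\tau$, it does not depend on $\la$.

\begin{lemma}\label{equiv}
$P_\tau(gx)=gP_\tau(x)$ for every positive real root $\be$ and $g\in G_\be$.
\end{lemma}
\begin{proof}
It suffices to treat $\be=\al_i$. Choose $\la$ with $\pr{\la}{\al_i^\vee}=-1$, so that $\chi_\la$ is $G_{\al_i}$-invariant. Then $\mathcal L_\la$ is the sum of three operators. The first is half the Laplacian of $G_{\al_i}/K_{\al_i}$. The second has constant coefficients along $\ker\al_i\subset\ov{\mf a}$. The third is $\sum E^2$, taken over the nilradical of the minimal parabolic subalgebra of $\al_i$. Since $K_{\al_i}$ acts orthogonally on this nilradical, all three commute with $G_{\al_i}$. Hence so does the diffusion, on each finite dimensional quotient on which $G_{\al_i}$ acts.
\end{proof}

\section{Invariant Measures at the Archimedean Places}

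We first construct a measure $\La$ which is semi-invariant under the opposite Borel subgroup. Then we study its translates by positive root subgroups. The measure of Theorem \ref{local} will be an ergodic component of $\La$.

\subsection{The stationary measure}

Take $\la=\la_*$ in \eqref{sde}. Let $\tau$ run over $(-\infty,0]$, and normalize $H_\tau=B_\tau+e\tau H_{\la_*}$ by $B_0=0$. Then
\begin{equation}\label{amp}
\sigma_E(\tau)=\sqrt2\exp(\kappa\tau\deg\be+\pr{\be}{B_\tau}),\qquad\kappa=ek/6h^\vee>4,
\end{equation}
and $|\pr\be{B_\tau}|\le\sqrt2\|B_\tau\|$. Let $v^S$ be the value at time $0$ of the solution with $u_{-S}=1$. Each coordinate of $v^S$ is a finite sum of iterated integrals of the $\sigma_E$, which decay exponentially as $\tau\to-\infty$. So we may also take $S=\infty$, and $v^S\to v^\infty$ in probability. Let $\nu$ be the law of $v^\infty$ on $\wh U$, and define
\[
\La(\vp)=\int_{\ov A}\int_{\wh U}(\vp/\chi_*)(av)\,d\nu(v)\,da.
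\]

\begin{lemma}\label{moment}
The matrix coefficients of $\Ad(v^{-1})$ on $\wt{\mf g}_F$ lie in $L^2(\nu)$.
\end{lemma}
\begin{proof}
Let $Z$ be a weight vector and $Y_\tau=\Ad(u_\tau^{-1})Z$. Then
\begin{equation}\label{Y}
dY=\sum_E\sigma_E[Y,E]\,dW^E+\tfrac12\sum_E\sigma_E^2[[Y,E],E]\,d\tau.
\end{equation}
Let $Y^\eta$ be the component whose weight exceeds that of $Z$ by $\eta$, and put $y^\eta_\tau=\exp(-\pr\eta{H_\tau})Y_\tau^\eta$. It depends only on the increments of $H$ and $W$ before time $\tau$. For $\eta>0$, \eqref{Y} expresses $y_\tau^\eta$ as a finite sum of integrals over $\tau'<\tau$, against $dW^E_{\tau'}$ or $d\tau'$. Each integrand is $\exp(-\pr\eta{H_\tau-H_{\tau'}})$ times a linear function of some $y^{\eta'}_{\tau'}$ with $\eta'<\eta$. These two factors are independent. The first has $L^2$ norm
\[
\exp\big(-(\kappa\deg\eta-(\eta,\eta))(\tau-\tau')\big).
\]
As $\eta$ is a difference of two weights of $\wt{\mf g}$, we have $(\eta,\eta)\le8<\kappa\deg\eta$. By induction on $\eta$, $y_\tau^\eta$ is bounded in $L^2$ uniformly in $\tau$.
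\end{proof}

\begin{prop}\label{Lam}
The measure $\La$ is invariant under $U^-$ and $T_c$, and $a\La=\chi_*(a)\La$ for $a\in\ov A$. Every measure $\La'\le\La$ with these properties is a multiple of $\La$.
\end{prop}
\begin{proof}
The assertions for $T_c$ and $\ov A$ are clear. Fix a real root $\be>0$ and $z\in F$. For $b\in\ov A$ with $y=b^\be\le1$, let $g_b\in G_\be$ be the image of
\[
(1+z\bar zy^2)^{-1/2}\begin{pmatrix}1&-\bar zy^2\\ z&1\end{pmatrix}.
\]
Put $g_b=1$ if $y>1$. Then $g_b$ stays in a compact set, and $g_b\in bK_\be b^{-1}$. By Lemma \ref{equiv} it fixes $P_S(b)$. The diffusion which starts at $b=a\exp H_{-S}$ at time $-S$ is at $av^S$ at time $0$. Integrating over $b\in\ov A$, we get for a test function $\vp$
\[
\int_{\ov A}\Ex\Big[\frac{\vp(av^S)}{\chi_*(a)}\Big]da=
\int_{\ov A}\Ex\Big[\frac{\vp(g_b\,av^S)}{\chi_*(a)}\Big]da,\qquad b=a\exp H_{-S}.
\]
As $S\to\infty$ we have $b^\be\to0$ almost surely, so $g_b\to x_{-\be}(z)$. By (C) and dominated convergence, $\La(\vp)=(x_{-\be}(z)\La)(\vp)$ whenever $M$ is large. This proves $U^-$-invariance.

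Now let $\La'$ be given. Then $\chi_*\La'=da\otimes\nu'$ with $\nu'\le\nu$. By Lemma \ref{moment}, $Z\cdot\vp$ is $\La'$-integrable for every test function $\vp$ and $Z\in\wt{\mf g}_F$. Suppose that $Z$ generates a $U^-$-conjugate of a negative real root subgroup. Integrating $Z\cdot\vp$ along this subgroup from $0$ to $1$ and using Fubini's theorem, we get $\La'(Z\cdot\vp)=0$. Such $Z$ span the negative nilpotent subalgebra. Indeed, modulo real root vectors, the root space of $-j\delta$ is spanned by the $x_{-\al_i}(1)$-conjugates of root vectors of $\al_i-j\delta$, $1\le i\le n$.

Each $E\cdot\vp$ is a test function, so Lemma \ref{casimir} gives
\[
\La'(\mathcal D\vp)=\La'(\Omega_0\vp)=\epsilon_{\la_*}\La'(\vp).
\]
By \eqref{doob}, $da\otimes\nu'$ kills $\mathcal L_{\la_*}C_c^\infty(\ov X_M)$. Hence the image of $\nu'$ is infinitesimally invariant for the induced diffusion on $\ov A\bs\ov X_M=\wh U_M$. This diffusion is conservative and elliptic. So the image of $\nu'$ is invariant, by Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK}, and there is at most one invariant probability measure. The same applies to $\nu$, for every $M$. Thus $\nu'$ is a multiple of $\nu$.
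\end{proof}

The proof characterizes $\La$ without reference to Brownian motion. It is the only measure with these invariance properties for which $\nu$ is a probability measure with integrable adjoint matrix coefficients.

\subsection{Translation by positive root subgroups}

We write $\|\cdot\|_{TV}$ for the total variation norm.

\begin{prop}\label{tv}
Let $\ve>0$. Then $\|x_\be(z)\nu-\nu\|_{TV}\to0$ as $\sqrt{z\bar z}\,\exp(\ve\deg\be)\to0$, uniformly in the positive real root $\be$.
\end{prop}
\begin{proof}
We condition on the whole path $H$. In this proof $\Ex$ is the conditional expectation, and constants may depend on $H$ and $\ve$ but not on $\be$ or $M$. Let $Z$ be a unit root vector of $\be$. It suffices to prove, for almost every $H$, that
\begin{equation}\label{ibp}
\Big|\Ex\,\frac d{dy}\Big|_{y=0}f(\exp(yZ)u_0)\Big|\le C\exp(\ve\deg\be)\sup|f|
\qquad(f\in C_c^\infty(\wh U_M)).
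\end{equation}
Indeed, the conditional total variation is then at most the minimum of $2$ and $C\sqrt{z\bar z}\exp(\ve\deg\be)$, and we may integrate over $H$ by dominated convergence.

We work modulo degrees greater than $M$. Let $\xi=(\xi^E_\tau)$ be adapted and square integrable. Let $Y$ solve \eqref{Y} with the added term $\sum\sigma_E\xi^EE\,d\tau$ and with $Y_{-\infty}=Z$. Then $u_\tau Y_\tau$ is the first variation of $u_\tau$ when we multiply on the left by $\exp(yZ)$ and replace $dW$ by $dW+y\xi\,d\tau$. Suppose that $Y_0=0$. Integration by parts on Wiener space \cite[\S1.3]{Nu} shows that the left side of \eqref{ibp} equals $|\Ex[f(u_0)\int\xi\,dW]|$. This is at most $(\Ex\int\|\xi\|^2d\tau)^{1/2}\sup|f|$.

We remove the graded components $Y^{(m)}$ of $Y$ one at a time. Put $\tau_0=-\ve/\kappa$ and $\tau_m=\tau_{m-1}+bm^{-5/4}$, with $b>0$ chosen so that $\tau_m\to0$. Let $\xi=0$ before $\tau_0$. On $I_m=[\tau_{m-1},\tau_m]$ define $\xi$ by
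\[
\sum_E\sigma_E\xi^EE=-Y^{(m)}_{\tau_{m-1}}/|I_m|.
\]
The brackets in \eqref{Y} raise the degree. By induction, the components of degree less than $m$ vanish on $I_m$, and $Y^{(m)}$ decreases linearly to $0$ there. Hence $Y_0=0$.

To bound $\xi$ we use the norms $\|Y\|_R^2=\sum_mR^{2m}\|Y^{(m)}\|^2$. The added term only decreases them, so It\^o's formula gives
\begin{equation}\label{gron}
\frac d{d\tau}\Ex\|Y\|_R^2\le C\Big(\sum_E\sigma_E^2R^{2\deg E}\Big)\Ex\|Y\|_R^2.
\end{equation}
Put
\[
\eta_m=\kappa b(m+1)^{-1/2},\qquad R_m=\exp(-\kappa\tau_m-\eta_m),\qquad
V_m=\Ex\|Y_{\tau_m}\|_{R_m}^2.
\]
For $R=R_0$ the sum in \eqref{gron} is integrable over $(-\infty,\tau_0]$, by \eqref{amp}. Hence $V_0\le CR_0^{2\deg\be}\le C\exp(2\ve\deg\be)$. For $R=R_m$ and $\tau\in I_m$ the sum is at most $C/\eta_m$. We also have
\[
\log(R_m/R_{m-1})=-\kappa bm^{-5/4}+\eta_{m-1}-\eta_m\le-\tfrac12\kappa bm^{-5/4}.
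\]
Since $Y_{\tau_{m-1}}$ has no component of degree less than $m$, it follows that
\[
V_m\le\exp\big(Cm^{-3/4}-\kappa bm^{-1/4}\big)V_{m-1},
\quad\text{and so}\quad V_m\le C\exp(-\kappa bm^{3/4})V_0.
\]
Finally $\sigma_E\ge C^{-1}\exp(\kappa m\tau_{m-1})$ on $I_m$ when $\deg E=m$. Therefore
\[
\Ex\int_{I_m}\|\xi\|^2d\tau\le C|I_m|^{-1}\exp(2m\eta_{m-1})V_{m-1}
\le Cm^{5/4}\exp(2\kappa b\sqrt m)V_{m-1}.
\]
The sum over $m$ is at most $CV_0$, which proves \eqref{ibp}.
\end{proof}

\subsection{Ergodic components}

We call an invariant measure of level $s$ \emph{ergodic} if every smaller invariant measure is a multiple of it. Let $\Psi$ be one of the functions $\chi_\la$ of level $s$ with $\la$ real. By (C), a measure $\mu$ with $\mu(\Psi)<\infty$ is $N_\theta^-$-invariant as soon as it is invariant under the countable group of points of $N_\theta^-$ over $\mathbb Q$, or over $\mathbb Q(i)$ if $F=\C$. This condition says that $\Psi\mu$ is quasi-invariant with a prescribed Radon-Nikodym cocycle. So the ergodic decomposition theorem \cite{GS} applies. Every such $\mu$ is uniquely a mixture of ergodic measures with $\Psi$-mass $1$. Moreover there is one Borel map on $\ov X$ which, for every such ergodic measure $\mu$, takes the value $\mu$ at $\mu$-almost every point.

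\begin{prop}\label{comp}
Let $\theta$ be a maximal proper subset of $\wt\Delta$. There is an ergodic $N_\theta^-$-invariant measure $\mu_\theta$ of level $s$ on $X$, invariant under $K_\theta$, such that
\begin{equation}\label{dec}
\La=\int_{\ov A}\int_{T_c}\int_{U_\theta^-}\chi_*(a)^{-1}\,ayu\mu_\theta\;du\,dy\,da.
\end{equation}
\end{prop}
\begin{proof}
Let $M_\theta$ be the Lie group generated by $G_\theta$, $T_c$ and $\ov A$ modulo the center $F^\times$. It has the Borel subgroup $B_\theta=T_c\ov AU_\theta^-$. Choose $\Psi$ to be $G_\theta$-invariant. Then $M_\theta$ acts on $\Psi$ by a character. The quotient of $\ov X$ by the unipotent radical of the standard parabolic subgroup of $\theta$ is $Y_\theta=G_\theta/K_\theta\times\R$, the second coordinate being $r$. Call an $N_\theta^-$-invariant measure $\mu$ \emph{good} if the image of $\Psi\mu$ on $Y_\theta$ has finite mass and finite second moment.

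\textit{Step} 1: \textit{there is a non-zero good measure below} $\La$. The image of $\Psi\La$ on $Y_\theta$ is a Radon measure. It is semi-invariant under the simply transitive group $\ov AU_\theta^-$, by Proposition \ref{Lam}. So its density at $(gK_\theta,r)$, relative to the invariant measure, is an exponential function of $r$ times
\[
\|g^{-1}y_-\|^{-es/h^\vee}.
\]
Here $y_-$ is a lowest weight vector in the irreducible $G_\theta$-module whose highest weight $\rho_\theta$ is half the sum of the positive roots. For $u\in U_\theta^+$ the measure $u\La$ is $N_\theta^-$-invariant, and its density is obtained by replacing $y_-$ by $uy_-$.

In any neighborhood of $1$ in $U^+_\theta$ we can find $u_1=1,u_2,\dots,u_l$ such that the $u_jy_-$ form a basis of the module. If the neighborhood is small, then $\min_ju_j\La\ne0$ by Proposition \ref{tv}. Restrict this minimum to $0\le r\le1$. Its density is at most $C\exp(-(es/h^\vee)\pr{\rho_\theta}H)$, where $H$ is the Cartan projection of $g$. The volume density is at most $C\exp(2e\pr{\rho_\theta}H)$. As $s>2h^\vee$, the measure is good.

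\textit{Step} 2: \textit{the components form one $B_\theta$-orbit}. The group $B_\theta$ preserves the class of good measures which are absolutely continuous with respect to $\La$. By Step 1 and the last assertion of Proposition \ref{Lam}, $\La$ is a countable sum of good measures. Let $\mathcal E$ be the standard Borel space of good ergodic measures up to scalars. Then $\La$ corresponds to a $\sigma$-finite measure $\Pi$ on $\mathcal E$, and $\Pi$ is quasi-invariant and ergodic under $B_\theta$. The barycenter of the image of $\Psi\mu$ defines an $M_\theta$-equivariant Borel map $\mathcal E\to Y_\theta$. The group $B_\theta$ is transitive on $Y_\theta$ with compact stabilizers. Hence $B_\theta\bs\mathcal E$ is countably separated, and $\Pi$ is carried by one orbit. Let $\mu_\theta$ be a point of this orbit whose barycenter is the origin. By the semi-invariance of $\La$ and the uniqueness of Haar measure, \eqref{dec} holds after scaling $\mu_\theta$.

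\textit{Step} 3: \textit{the stabilizer}. The stabilizer $C$ of $\mu_\theta$ in $M_\theta$ is a closed subgroup of $T_cK_\theta$. By Proposition \ref{tv}, for $u\in U_\theta^+$ near $1$ the measures $u\La$ and $\La$ are not mutually singular. So the same holds for $u\Pi$ and $\Pi$. This means that $ub\in B_\theta C$ for a set of $b\in B_\theta$ of positive measure. As $U_\theta^+B_\theta$ is open, $B_\theta C$ has positive measure in $M_\theta$. So the compact group $C$ has an open orbit on the connected manifold $B_\theta\bs M_\theta$. Its identity component is therefore a subgroup of $K_\theta$ which is transitive on this manifold.

If $F=\R$, this subgroup equals $K_\theta$ by dimension. If $F=\C$, its Lie algebra $\mf c$ satisfies $\mf c+\mf t=\mf k_\theta$ for every Cartan subalgebra $\mf t$ of $\mf k_\theta$. By Kostant's convexity theorem every vector of $\mf k_\theta$ is orthogonal to some $\mf t$. Hence $\mf c^\perp=0$. In both cases $K_\theta\subset C$.
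\end{proof}

The next definition makes sense over any local field. A non-zero $T_c$-invariant measure $\om$ of level $s$ is \emph{horospherical} if for every $i=0,\dots,n$
\begin{equation}\label{H}
\om=\int_Fx_{-\al_i}(z)\om_i\,dz,
\end{equation}
where $\om_i$ is invariant under $N_i^-$ and $K_{\al_i}$. Such a measure is $U^-$-invariant.

\begin{prop}\label{horo}
For some $r_*\in\R$ the measure $\om=\exp(r_*d)\int_{U_\Delta^-}u\mu_\Delta\,du$ is horospherical. It has the following properties.

$($i$)$ $\om(\chi_*)<\infty$, and the image of $\chi_*\om$ under $av\mapsto v$ is a multiple of $\nu$.

$($ii$)$ There are Borel maps $p_i:\ov X\to G_{\al_i}/K_{\al_i}$ such that $p_i=gK_{\al_i}$ almost everywhere for $ag\om_i$, whenever $g\in G_{\al_i}$ and $a\in\exp(\ker\al_i)$.
\end{prop}
\begin{proof}
Put $\om^\theta=\int_{U_\theta^-}u\mu_\theta\,du$. It is $U^-$-invariant, and it is ergodic because $U_\theta^-$ permutes its $N_\theta^-$-components transitively. Comparing \eqref{dec} with the definition of $\La$, we get $\om^\theta(\chi_*)=1$, and also (i) because $T_c\subset K_\Delta$.

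Suppose that $\al_i\in\theta$ and $a\in\exp(\ker\al_i)$. Then $a\om^\theta$ satisfies \eqref{H} for this $i$, with
\[
\om_i=a\int_{U_\theta^-\cap N_i^-}u\mu_\theta\,du.
\]
Taking $\theta=\Delta$, we see that $\exp(rd)\om^\Delta$ satisfies \eqref{H} for all $i\ge1$ and $r\in\R$. Now take $\theta$ containing $\al_0$. By \eqref{dec} and the uniqueness of the ergodic decomposition of $\La$ under $U^-$, $\om^\theta$ is a multiple of an $\ov A$-translate of $\om^\Delta$. Since $\ov{\mf a}=\ker\al_0\oplus\R d$, some $\exp(r_*d)\om^\Delta$ satisfies \eqref{H} for $i=0$ too.

To define $p_i(x)$, take the barycenter of the $N_\theta^-$-component of $x$, with $\theta$ chosen as above. Then project it along $U_\theta^-\cap N_i^-$ and $\exp(\ker\al_i)$.
\end{proof}

\section{The Gindikin-Karpelevich Formula}

In this section we prove Theorem \ref{local}. The classical proof runs along a reduced word for the longest element of the Weyl group. We use finite words from both ends instead, and treat the remaining factor by Liouville's theorem.

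\subsection{Two recursions}

Let $F$ be any local field and let $\om$ be horospherical. For $w\in\wt W$ the measure $w\om$ is $N_w$-invariant. For real $\la$ with $\pr\la c=k$ we put
\[
I(w,\la)=(w\om)(\chi_\la\vt_w)\in(0,\infty].
\]

\begin{lemma}\label{rec}
$($i$)$ If $\be=w\al_i>0$ and $\pr\la{\be^\vee}>0$, then
\[
I(w,\la)=\bc(\pr\la{\be^\vee})\,I(ww_i,\la).
\]
$($ii$)$ If $w^{-1}\al_i>0$ and $\pr\la{\al_i^\vee}>0$, then
\[
I(w,\la)=\bc(\pr\la{\al_i^\vee})\,I(w_iw,w_i\la).
\]
\end{lemma}
\begin{proof}
(i) We have $N_w\subset wN_i^-w^{-1}$ and $N_{ww_i}=U_\be\ltimes N_w$. By \eqref{H},
\[
w\om=\int x_{-\be}(z)w\om_i\,dz,\qquad ww_i\om=\int x_\be(z)w\om_i\,dz.
\]
For $g\in G_\be$ the measure $gw\om_i$ is $N_w$-invariant. Put $J(g)=(gw\om_i)(\chi_\la\vt_w)$. This function is right $K_\be$-invariant and left $U_\be$-invariant. An element $a$ of the torus has modulus $|a|^{\wt\rho-w\wt\rho}$ on $N_w$, so
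\[
J(h_\be(y)g)=|y|^{\pr{\la+w\wt\rho}{\be^\vee}}J(g)=|y|^{\pr\la{\be^\vee}+1}J(g).
\]
By \eqref{rk1}, $I(w,\la)=\bc(\pr\la{\be^\vee})J(1)$. Also $I(ww_i,\la)=J(1)$, because the function $\int\vt_{ww_i}(x_\be(z)\,\cdot)\,dz$ is an admissible choice of $\vt_w$.

(ii) The measure $w\om$ is invariant under $w_i^{-1}N_{w_iw}w_i=U_{-\al_i}\ltimes N_w$. Integrate first along $U_{-\al_i}$, and use
\[
\int_F\chi_\la(x_{-\al_i}(z)x)\,dz=\bc(\pr\la{\al_i^\vee})\chi_{w_i\la}(w_ix),
\]
which follows from \eqref{rk1}.
\end{proof}

\subsection{The rotation parameter}

Now let $F$ be archimedean, and let $\om$ be as in Proposition \ref{horo}. It is carried by $\{r=r_*\}$.

\begin{lemma}\label{shift}
$r_*\le0$.
\end{lemma}
\begin{proof}
For an $N_w$-invariant measure $\mu$, let $[\mu]_w$ be the probability measure
\[
f\mapsto\mu(\chi_*\vt_wf)/\mu(\chi_*\vt_w)
\]
on $N_w$-invariant Borel functions $f$. The denominators below are finite by Lemma \ref{rec}(i). Let $\be=w\al_i>0$ and $b_\be(z)=h_\be((1+z\bar z)^{-1/2})$. Then $b_\be(z)$ lies in $A$ modulo the center, and $x_{-\be}(z)\in b_\be(z)x_\be(\bar z)K_\be$. Inserting $f$ in the proof of Lemma \ref{rec}(i), we get for $a\in A$
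\begin{equation}\label{step}
[aw\om]_w=\Ex\,[ab_\be(z)x_\be(\bar z)w\om_i]_w,
\end{equation}
where $z$ has density proportional to $(1+z\bar z)^{-e(\pr{\la_*}{\be^\vee}+1)/2}$. The same proof shows that $[ax_\be(\bar z)w\om_i]_w$ restricts to $[aww_i\om]_{ww_i}$ on $N_{ww_i}$-invariant functions.

Take an infinite reduced word $w_{i_1}w_{i_2}\cdots$. For $l\ge1$ put $w=w_{i_1}\cdots w_{i_{l-1}}$, $i=i_l$ and $\be_l=w\al_i$. By Proposition \ref{horo}(ii) there is a Borel function $\xi_l:\ov X\to F$ which equals $y$ almost everywhere for $x_{\be_l}(y)aw\om_i$, for all $y\in F$ and $a\in A$. We may take it $N_w$-invariant, by passing to its essential value on each $N_w$-orbit. Applying \eqref{step} $l$ times, we see that under $[a\om]_1$ the function $\xi_l$ has the law of
\[
\big(ab_{\be_1}(z_1)\cdots b_{\be_l}(z_l)\big)^{\be_l}\,\bar z_l,
\]
with independent $z_1,\dots,z_l$ distributed as above. We also see that $\xi_l(x_{\be_l}(y)x)=\xi_l(x)+y$ almost everywhere.

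The $\be_l$ are distinct, so $\pr{\la_*}{\be_l^\vee}\to\infty$ and $\Ex\log(1+z_l\bar z_l)\to0$. The pairings of real roots with real coroots are bounded. Therefore
\begin{equation}\label{small}
l^{-1}\log^+|\xi_l|\to0\quad\text{in probability under }[a\om]_1.
\end{equation}
Let $m$ be the law of $a\exp(r_*d)v$, where $a$ is uniform in a ball of $A$ and $v$ is independent with law $\nu$. By Proposition \ref{horo}(i), $m$ is absolutely continuous with respect to a mixture of the $[a\om]_1$. So \eqref{small} also holds under $m$.

Let $j_l=\pr{\be_l}d$. As the $\be_l$ are distinct, $j_l\ge l/|\Phi|-1$ along a subsequence. Suppose that $r_*>0$, and put $y_l=\exp(j_lr_*/2)$. Along the subsequence the set $\{|\xi_l|<|y_l/2|\}$ has measure tending to $1$ under $m$, and to $0$ under $x_{\be_l}(y_l)m$. On the other hand
\[
x_{\be_l}(y_l)\,a\exp(r_*d)v=a\exp(r_*d)\,x_{\be_l}\big(a^{-\be_l}\exp(-j_lr_*/2)\big)v,
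\]
and $\deg\be_l=O(j_l+1)$. So $\|x_{\be_l}(y_l)m-m\|_{TV}\to0$ by Proposition \ref{tv}. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{local}}\label{rigid}

For $\la\in kL+\mf h^*+\C\delta$ put
\[
C(\la)=\prod_{\al\in\Phi_+}\bc(\pr\la{\al^\vee})\prod_{j\ge1}\prod_{\al\in\Phi}
\frac{\bc(\pr{\la}{(\al+j\delta)^\vee})}{\bc(\pr{kL}{(\al+j\delta)^\vee})},
\]
\[
C_w(\la)=C(\la)\prod_{\be\in\wt\Phi_w}\bc(\pr\la{\be^\vee})^{-1}.
\]
The function $\bc(x)$ has no zeros or poles for $\re x>0$. For $\re x\ge1$ we have $(\log\bc)'(x)=O(|x|^{-1})$ and $(\log\bc)''(x)=O(|x|^{-2})$. Pairing $\al$ with $-\al$, we see that the product converges.

The function $C_{w_i}$ is $w_i$-invariant. Indeed $w_i$ permutes the positive real roots other than $\al_i$. It changes the partial product over $j\le J$ only by boundedly many factors with $j=J+O(1)$. The factors belonging to $\al$ and to $-\al$ occur with opposite exponents, so they cancel as $J\to\infty$.

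Let $\mathcal A$ be the set of real $\la$ with $\pr\la c=k$ and $\pr\la{\al_i^\vee}>0$ for all $i$. Let $\mathcal A_w$ be the convex hull of $\mathcal A\cup w\mathcal A$. The factors of $C_w$ correspond to the real roots in $\wt\Phi_+\cap w\wt\Phi_+$, whose coroots are positive on $\mathcal A_w$. So $C_w$ is holomorphic and non-zero on the tube over $\mathcal A_w$.

\textit{Step} 1: \textit{finiteness}. The function $I(w,\cdot)$ is the Laplace transform of a positive measure, and
\begin{equation}\label{del}
I(w,\la+x\delta)=\exp(exr_*)I(w,\la).
\end{equation}
By Lemma \ref{rec}, for $\la\in\mathcal A$ the numbers $I(1,\la)$, $I(w,\la)$ and $I(w,w\la)$ are all finite or all infinite. We know that $I(1,\la_*)<\infty$. So $I(w,\cdot)$ is finite on the segment from $\la_*$ to $w\la_*$, and $I(1,\cdot)$ is finite on the part of this segment inside $\mathcal A$. Modulo $\delta$ the directions of these segments are dense. By convexity $I(1,\cdot)$ is finite on $\mathcal A$. It follows that $I(w,\cdot)$ is finite on $\mathcal A_w$ and holomorphic on the tube over $\mathcal A_w$.

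\textit{Step} 2: \textit{periodicity}. By Lemma \ref{rec}(i) the functions $I(w,\cdot)/C_w$ agree over $\mathcal A$. The convex sets $\mathcal A_w$ all contain $\mathcal A$, and they cover the real hyperplane $\pr\la c=k$. So these functions glue to an entire function $\mathcal R$. Lemma \ref{rec} with $w=1$ gives $I(w_i,\la)=I(w_i,w_i\la)$ on $\mathcal A$. Hence $\mathcal R$ is $\wt W$-invariant. By \eqref{del}, the function
\[
\mathcal R_0(\la)=\exp\big(-er_*(\la,\la)/2k\big)\mathcal R(\la)
\]
is invariant under $\wt W$ and under translation by $\C\delta$. So it is periodic under $kQ^\vee$, where we identify $\mf a$ with $\mf a^*$.

\textit{Step} 3: \textit{boundedness}. Fix $\la\in\mathcal A$, $y\in\mf a^*$ and a regular $\xi\in Q^\vee$. For $l\ge1$ let $w=T_{2l\xi}$ and $\la_l=\la+lk\xi$. Modulo $\delta$, $\la_l$ is the midpoint of $\la$ and $w\la$. By positivity,
\[
|I(w,\la_l+iy)|\le I(w,\la_l).
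\]
Let $\be$ be a root occurring in $C_w$. The numbers $\pr\la{\be^\vee}$ and $\pr{w\la}{\be^\vee}$ are positive and differ by at least $2lk$. So $x_\be=\pr{\la_l}{\be^\vee}\ge lk$. The $x_\be$ lie in $|\Phi|$ arithmetic progressions with steps at least $k$. In the Taylor expansion of $\log\bc$ at $x_\be$ in an imaginary direction, the linear term is imaginary. Hence
\[
\log\left|\frac{C_w(\la_l+iy)}{C_w(\la_l)}\right|=O\Big(\|y\|^2\sum_\be x_\be^{-2}\Big)=O(\|y\|^2/l).
\]
Letting $l\to\infty$ and using periodicity, we obtain
\[
|\mathcal R_0(\la+iy)|\le\exp(er_*\|y\|^2/2k)\,\mathcal R_0(\la).
\]
By Lemma \ref{shift} the entire function $\mathcal R_0$ is bounded, so it is a positive constant. The same inequality now forces $r_*=0$.

\textit{Step} 4: \textit{conclusion}. Since $r_*=0$ and $\mu_\Delta$ is $K$-invariant, we have $w_\Delta\om=\int_{U_\Delta^+}u\mu_\Delta\,du$. Therefore $\mu_\Delta(\chi_\la)=I(w_\Delta,\la)=\mathcal R_0C_{w_\Delta}(\la)$ on $\mathcal A$. So $\mu=\mathcal R_0^{-1}\mu_\Delta$ satisfies \eqref{GK} when $kL+\la\in\mathcal A$.

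Let $x_0\in G(F)/K$ be the point obtained from $x\in X/F^\times=G(F[[t]])/K$ by setting $t=0$. Then $\mu(\chi_{kL+\la})$ is the spherical transform of the image of $h_s\mu$ under $x\mapsto x_0$. In particular it is $W$-invariant in $\la$. By convexity it converges absolutely on the whole tube in the theorem, and \eqref{GK} holds there by analytic continuation. \qed

\subsection{The non-archimedean case}\label{padic}

Let $F$ be $p$-adic with residue field of order $q$. Let $\mu'$, $\om'$ and $\om_i'$ be the counting measures on the orbits of $o$ under $N^-(F)$, $U^-(F)$ and $N_i^-(F)$. The stabilizers are the groups of $\mathcal O$-points. So $\om'=\int_{U_\Delta^-}u\mu'\,du$, and $\om'$ is horospherical. The affine Gindikin-Karpelevich formula of \cite{BGKP,BKP} states that for $\la\in\mathcal A$
\begin{equation}\label{bgkp}
\om'(\chi_\la)=\mf m\prod_{\be^\vee>0}\bc(\pr\la{\be^\vee})^{\operatorname{mult}\be^\vee}.
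\end{equation}
The product runs over all positive coroots. The correction factor $\mf m$ depends only on $G$, $q$ and $k$. By \cite{Mac} it is a product of factors $(1-q^{-b-jk})^{\pm1}$ with $b\ge0$ and $j\ge1$, with boundedly many for each $j$.

The positive coroots in $jc+Q^\vee$, counted with multiplicity, correspond to the weights of $R_j$. We put
\[
Z=\mf m\prod_{j\ge1}\bc(jk)^{\dim R_j}=1+O(q^{-k}),\qquad\mu=Z^{-1}\mu',\qquad\om=Z^{-1}\om'.
\]
By Lemma \ref{rec}(i) and the argument of Step 4, $\mu$ satisfies \eqref{GK} in the range of Theorem \ref{local}. In particular the total mass of $h_s\mu$, and its mass at $o$, are both $1+O(q^{-2})$.

\section{Opposite Coefficients of Eisenstein Series}

Now $F$ is a number field. We define the opposite constant term and prove its absolute convergence. Then we evaluate it and the opposite Whittaker coefficient. Throughout, $|\q|>1$ and $s>\max(25h^\vee,c_\q)$.

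\subsection{Definition and absolute convergence}\label{defct}

Write $\Gamma=\wh G(F\langle t\rangle)$ and $P(F)=\wh G(F\langle t\rangle_+)$ for the groups of rational points in \cite{Liu}. On $\wh G(\A\langle t\rangle)\sigma(\q)/\wh K$ put $\wt f_s(x)=h_s(x)f(x_0)$ and
\[
E(s,f,x)=\sum_{\gamma\in P(F)\bs\Gamma}\wt f_s(\gamma x),\qquad
E(s,h,x)=\sum_{\gamma\in P(F)\bs\Gamma}h_s(\gamma x).
\]
By \cite[Theorem 1.2]{Liu} both series converge absolutely at every point. By \cite[Theorem 1.3]{Liu} we may take $c_\q$ bounded for large $|\q|$.

By the last sentence of \S\ref{padic}, the product of the measures $h_s\mu_v$ is finite and is carried by the restricted product of the $X_v/F_v^\times$. It defines a measure $\mu_\A$ of level $s$ on $\wh G(\A\langle t\rangle)/\wh K$, invariant under $K=\prod K_v$ and under $N^-(\A)$. We define $\om_\A$ in the same way from the measures $\om_v=\int_{U_\Delta^-}u\mu_v\,du$.

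The group $N^-(F)$ injects into $P(F)\bs\Gamma$. So
\[
\vt(x)=h_s(x)\Big/\sum_{\gamma\in N^-(F)}h_s(\gamma x)
\]
is well defined, and $\sum_{\gamma\in N^-(F)}\vt(\gamma x)=1$. Let $g=m\sigma(\q)$ with $m\in G(\A)$. Then $g\mu_\A$ is $N^-(F)$-invariant. For an $N^-(F)$-invariant Borel function $\vp$ of level $s$ we define
\[
\vp_{P^-}(g)=(g\mu_\A)(\vt\vp).
\]
This is the integral of $\vp$ modulo $N^-(F)$. Neither its absolute convergence nor its value depends on the partition of unity $\vt$.

\begin{lemma}\label{conv}
$(g\mu_\A)(\vt E(s,h,\cdot))$ is finite, and locally bounded in $m$.
\end{lemma}
\begin{proof}
Let $\la=kL+2\rho$, so that $\pr\la{\al_i^\vee}\ge2$ for all $i$. Reduction theory for $G$ gives $h_s(x)\le C\sum_{\gamma\in B(F)\bs G(F)}\chi_\la(\gamma x)$. So we may replace $E(s,h,x)$ by $\sum_{\gamma\in\wh B(F)\bs\Gamma}\chi_\la(\gamma x)$.

By the Birkhoff decomposition, the $N^-(F)$-orbits on $\wh B(F)\bs\Gamma$ have the representatives $w\gamma$, where $w\Delta\subset\wt\Phi_+$ and $\gamma\in B(F)\bs G(F)$. The stabilizer of $w\gamma$ is $(w\gamma)^{-1}N_w(F)w\gamma$. Unfolding, we see that this orbit contributes
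\[
\operatorname{vol}(N_w(F)\bs N_w(\A))\,(w\gamma g\mu_\A)(\chi_\la\vt_w).
\]
Write $\gamma m\in U_\Delta^+(\A)\,a(\gamma m)K$. The group $wU_\Delta^+w^{-1}$ lies in $\wh U$, and $N_{ww_\Delta}=wU_\Delta^+w^{-1}\ltimes N_w$. As in the proof of Lemma \ref{rec}(i), we obtain
\[
(w\gamma g\mu_\A)(\chi_\la\vt_w)=|a(\gamma m)\sigma(\q)|^{w^{-1}\la+\wt\rho}\prod_vI_v(ww_\Delta,\la).
\]

Let $\eta$ be the restriction of $w^{-1}\la$ to $\mf a$. It determines $w$, and it lies in a finite union of translates of a lattice. Moreover $\eta-2\rho$ is dominant, $l(w)\le C(1+\|\eta\|)$, and
\[
\pr{w^{-1}\la}d=(\|2\rho\|^2-\|\eta\|^2)/2k.
\]
For $m$ in a compact set, the fundamental weights are bounded above on the $\log|a(\gamma m)|$. Hence
\[
\sum_\gamma|a(\gamma m)|^{\eta+\rho}\le C^{\|\eta\|}\sum_\gamma|a(\gamma m)|^{3\rho}\le C^{1+\|\eta\|},
\]
by Godement's criterion for $G$. The product $\prod_vI_v(1,\la)$ converges by \eqref{GK} and Lemma \ref{rec}(i). For $\be\in\wt\Phi_{ww_\Delta}$ we have $2\le\pr\la{\be^\vee}\le C(1+l(w))$. For $x\ge2$ we have $\prod_v\bc_v(x)^{-1}\le Cx^{[F:\mathbb Q]/2}$. The volume is at most $C^{l(w)}$. By Lemma \ref{rec}(i), the total is therefore at most
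\[
\sum_\eta\exp\big(C(1+\|\eta\|)\log(2+\|\eta\|)\big)\,|\q|^{-\|\eta\|^2/2k},
\]
which is finite since $|\q|>1$.
\end{proof}

\subsection{Proof of Theorem \ref{global}}

The cusp form $f$ is bounded. By Lemma \ref{conv} the integral converges absolutely, and we may unfold it over the $N^-(F)$-orbits on $P(F)\bs\Gamma$. These have representatives $T_\xi\gamma$ with $\xi\in Q^\vee$ and $\gamma\in G(F)$.

Suppose that $\xi\ne0$. The stabilizer is conjugate to $N'(F)$, where $N'=P\cap T_\xi N^-T_\xi^{-1}$. This is a finite dimensional unipotent group. Its image in $G$ under $t=0$ has the roots $\al$ with $\pr\al\xi<0$, so it is the unipotent radical of a proper parabolic subgroup. The measure $T_\xi\gamma g\mu_\A$ is $N'(\A)$-invariant. So the contribution of the orbit has the inner integral $\int_{N'(F)\bs N'(\A)}\wt f_s(ux)\,du$, which vanishes by cuspidality.

For $\xi=0$ there is one orbit, with trivial stabilizer. Hence
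\[
E_{P^-}(s,f,m\sigma(\q))=\int f(mx_0)\,d(h_s\mu_\A)(x).
\]
Let $\la_v\in\mf h^*$ be the parameter of $\pi_v$, and let $\phi_{\la_v}$ be the zonal spherical function. Since $f$ is an unramified eigenform,
\[
\int_Kf(mym')\,dy=f(m)\prod_v\phi_{\la_v}(m_v').
\]
In particular $\phi_{\la_v}$ is bounded, so $\re\la_v$ lies in the convex hull of $W\rho$. For long $\al$ this gives $|\re\pr{\la_v}{\al^\vee}|\le h^\vee-1<k$. As $\mu_\A$ is $K$-invariant, we get
\[
E_{P^-}(s,f,m\sigma(\q))=f(m)\prod_v\mu_v(\chi_{kL+\la_v}).
\]
We have $(\al+j\delta)^\vee=\al^\vee+2jc/(\al,\al)$. The local factor $L_v(x,\pi,R_j)$ is the product of the $\zeta_v(x+\pr{\la_v}\eta)$ over the weights $\eta$ of $R_j$. Grouping the factors of \eqref{GK} by the coefficient of $c$, we find at every place
\[
\mu_v(\chi_{kL+\la_v})=\prod_{j\ge1}\frac{L_v(jk,\pi,R_j)}{L_v(jk+1,\pi,R_j)}\,\bc_v(jk)^{-\dim R_j}.
\]
The double product over $v$ and $j$ converges absolutely, and the theorem follows. \qed

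\subsection{The opposite Whittaker coefficient}\label{whit}

Let $\psi=\prod\psi_v$ be the standard character of $F\bs\A$. For $u\in U^-$ let $z_i(u)$ be its coordinate in $U^-/N_i^-=U_{-\al_i}$, and put $\psi(u)=\psi(\sum_{i=0}^nz_i(u))$.

There are functions $z_i$ on $X_v$ such that $z_i=z$ almost everywhere for $x_{-\al_i}(z)\om_i$. At the archimedean places they come from Proposition \ref{horo}(ii). At the finite places $z_i(uo)=z_i(u)$, defined modulo $\mathcal O_v$. For each $u\in U^-(F_v)$ we have $z_i(ux)=z_i(u)+z_i(x)$ for $\om_v$-almost all $x$. We may take $z_0$ strictly invariant under $U_\Delta^-(F_v)$, so that it is also determined $\mu_v$-almost everywhere.

Let $b=a\sigma(\q)$ with $a\in T(F_S)$ and $\q\in F_S^\times$. Assume that
\begin{equation}\label{supp}
\psi_v(b_v^{-\al_i}\mathcal O_v)=1\quad\text{for all finite $v$ and }i=0,\dots,n.
\end{equation}
Then $\Theta(bx)=\psi(\sum_ib^{-\al_i}z_i(x))$ is well defined, and $\Theta(ux)=\psi(u)\Theta(x)$ almost everywhere for $b\om_\A$. The integral
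\[
E_\psi^-(s,f,b)=\int_{U^-(F)\bs U^-(\A)}E(s,f,ub)\ov{\psi(u)}\,du
\]
is defined to be the integral of $E(s,f,\cdot)\ov\Theta$ modulo $U^-(F)$ against
\[
|a|^{-2\rho}\,b\om_\A=\int_{U_\Delta^-(\A)}ub\mu_\A\,du.
\]
It converges absolutely by Lemma \ref{conv}, since $U_\Delta^-(F)\bs U_\Delta^-(\A)$ is compact. Let $\mu_S$ be the product of the $\mu_v$ with $v\in S$, and put
\[
W_f(m)=\int_{U_\Delta^-(F)\bs U_\Delta^-(\A)}f(um)\ov{\psi(u)}\,du,
\]
\begin{equation}\label{JS}
J_S(a,\q)=\int W_f(ax_0)\,\ov{\psi(b^{-\al_0}z_0(x))}\,d(h_s\mu_S)(x).
\end{equation}
We call $f$ \emph{$\psi$-generic} if $W_f\neq0$.

\begin{proof}[Proof of Theorem \ref{whittaker}]
The $U^-(F)$-orbits on $P(F)\bs\Gamma$ are represented by the $w\in\wt W$ with $w^{-1}\Delta\subset\wt\Phi_+$. If $w\ne1$, choose $i$ with $w\al_i<0$. Then $-w\al_i$ is positive and not in $\Phi$. So $U_{-\al_i}$ lies in $N''=U^-\cap w^{-1}Nw$, where $N$ is the unipotent radical of $P$. The group $N''$ is normal in the finite dimensional stabilizer $U^-\cap w^{-1}Pw$. The function $\wt f_s(w\,\cdot)$ is $N''(\A)$-invariant, while $\psi$ is non-trivial on $N''(\A)$. Hence this orbit contributes zero.

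The orbit of $w=1$ contributes the integral \eqref{JS} with $\mu_\A$ in place of $\mu_S$. We may assume that $W_f\ne0$. Then $W_f(m)=W_f(m_S)\prod_{v\notin S}W_v(m_v)$, where $W_v$ is the unramified Whittaker function with $W_v(1)=1$. So the integral is $J_S(a,\q)\prod_{v\notin S}J_v$, where
\[
J_v=\int W_v(x_0)\ov{\psi_v(z_0(x))}\,d(h_s\mu_v)(x).
\]

Let $v\notin S$, and suppose first that $\la=kL+\la_v$ lies in $\mathcal A$. By \cite{CS}, $W_v$ is the Jacquet integral times $\prod_{\al\in\Phi_+}\zeta_v(1+\pr{\la_v}{\al^\vee})$. So $J_v$ is this product times $\om_v(\chi_\la\ov\Theta_v)$. The affine Casselman-Shalika formula \cite{Pat,PP}, at the identity element, reads
\[
\om_v'(\chi_\la\ov\Theta_v)=\mf m\prod_{\be^\vee>0}\zeta_v(1+\pr\la{\be^\vee})^{-\operatorname{mult}\be^\vee},
\]
with $\mf m$ as in \eqref{bgkp}. Dividing by $Z$, we get
\[
J_v=\prod_{j\ge1}L_v(jk+1,\pi,R_j)^{-1}\,\bc_v(jk)^{-\dim R_j}.
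\]
Since $\mu_v(h_s)<\infty$, only finitely many points of $N^-(F_v)o$ have a given height. So both sides are power series in $q_v^{-k}$ whose coefficients are Laurent polynomials in the Satake parameter. The identity of power series therefore holds for all $\la_v$. For the parameter of $\pi_v$ both series converge absolutely, because $W_v$ is bounded and $\re\la_v$ lies in the convex hull of $W\rho$. This proves the formula.

If $W_f\ne0$, then $W_f(a)\ne0$ for some $a\in T(F_S)$, and this forces \eqref{supp} for $i\ge1$. Let $|\q_v|_v\to\infty$ for all $v\in S$. Then \eqref{supp} eventually holds for $i=0$, and $c_\q$ stays bounded. By dominated convergence,
\[
J_S(a,\q)\to W_f(a)\prod_{v\in S}\mu_v(\chi_{kL+\la_v}),
\]
which is non-zero by \eqref{GK}.
\end{proof}

\end{document}
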